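\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\thesubsection}{\arabic{subsection}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem*{summ}{Summary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{prob}{Problem}
\newtheorem*{qn}{Question}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\bt}{b_2^{(2)}}

\title{Path stabilizers and the hyperbolicity of graphs of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite graph of word-hyperbolic groups with quasiconvex free edge groups, and suppose its second $L^2$-Betti number vanishes. We prove that $G$ is word-hyperbolic exactly when it has no Baumslag--Solitar subgroups. For free vertex groups, it is enough to exclude subgroups of positive Euler characteristic. This extends Mutanguha's theorem on HNN extensions over free factors, solves a problem of his, and recovers the recent solution of Gersten's conjecture. The proof has two parts:

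1) A homological count bounds the total rank of the stabilizers of paths of a given length in the Bass--Serre tree.

2) A geometric argument shows that, given such a bound, annuli flare unless there is a Baumslag--Solitar subgroup.
\end{abstract}

\section*{Overview}

A word-hyperbolic group contains none of the groups $BS(m,n)=\langle a,t\mid t^{-1}a^mt=a^n\rangle$. Gromov's question on the converse, for groups with a finite classifying space, was answered negatively by Italiano--Martelli--Migliorini \cite{IMM}. As far as we know, it is still open in dimension two (see \cite{GKL}), even in the following case.

\begin{qn}
Is a finite graph of finite rank free groups word-hyperbolic if it has no Baumslag--Solitar subgroups?
\end{qn}

Brinkmann \cite{Bri} gave a positive answer for mapping tori of automorphisms. Mutanguha \cite{Mut} extended this to the HNN extensions $F*_A=\langle F,t\mid t^{-1}at=\phi(a),\ a\in A\rangle$ in which $A$ is a free factor of $F$ and $\phi:A\to F$ is injective. Those groups have vanishing second $L^2$-Betti number. We show that this property is all that is needed.

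\begin{mthm}
Let $G$ be the fundamental group of a finite graph of word-hyperbolic groups $G_v$ whose edge groups are free and quasiconvex in the adjacent vertex groups. Assume one of the following:
\begin{enumerate}
\item[(a)] $\bt(G)=0$ or, more generally, $\bt(G)=\sum_v\bt(G_v)$;
\item[(b)] the vertex groups are free, and $\chi(H)\le0$ for every nontrivial subgroup $H\le G$ with a finite classifying space.
\end{enumerate}
Then $G$ is word-hyperbolic if and only if no $BS(1,n)$ with $n\ge1$ embeds in $G$.
\end{mthm}

The underlying graph is arbitrary, and nothing is assumed about intersections of edge groups. Hypothesis (b) is a group-theoretic form of Wise's nonpositive immersions; see \cite{JL} for its expected relation to (a). Case (b) says that \emph{every} finite graph of finite rank free groups is word-hyperbolic, contains some $BS(1,n)$, or has a nontrivial subgroup of positive Euler characteristic.

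A finitely generated subgroup $A\le F$ is \textbf{compressed} if it lies in no subgroup of smaller rank. Free factors, retracts, and vertex groups of cyclic splittings are examples.

\begin{mcor}
Let $A$ be a compressed subgroup of a finite rank free group $F$, and let $\phi:A\to F$ be any injective homomorphism. Then $F*_A$ is word-hyperbolic if and only if no $BS(1,n)$ with $n\ge1$ embeds in it.
\end{mcor}

For vertex groups of cyclic splittings, this solves \cite[Problem~1]{Mut}.

There are two closely related later works. Linton \cite{LinC} found canonical relatively hyperbolic structures on the groups of \cite{Mut}. OpenAI \cite{OAI} proved Gersten's conjecture, which is the hyperbolicity criterion for one-relator groups, by means of a restricted combination theorem. That theorem concerns an HNN extension of a torsion-free hyperbolic group with quasiconvex free associated subgroups $A$ and $B$. It assumes that $M\cap gM'g^{-1}$ is cyclic whenever $M,M'\in\{A,B\}$ and $g\notin MM'$, and that $A\cap B$ is strongly inert in both $A$ and $B$. The first assumption fails, for instance, if $B$ is a proper finite index subgroup of a noncyclic free subgroup. So the theorem contains neither Mutanguha's result nor the corollary above.

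Our proof is organized around the numbers
\[ r_n=\sum_{p}\max\{\operatorname{rank}(G_p)-1,\,0\}, \]
where $p$ ranges over the $G$-orbits of paths of length $n$ in the Bass--Serre tree and $G_p$ is the stabilizer. The splitting has \textbf{bounded path rank} if $\sup_{n\ge1}r_n<\infty$.

\begin{summ}
For splittings with hyperbolic vertex groups and quasiconvex free edge groups:
\begin{enumerate}
\item each of (a) and (b) implies bounded path rank (Sections~\ref{sHom}--\ref{sEuler});
\item bounded path rank and the absence of $BS(1,n)$ subgroups imply word-hyperbolicity (Sections~\ref{sCyc}--\ref{sFlare}).
\end{enumerate}
\end{summ}

The second statement is Theorem~\ref{comb}. It contains the combination theorem of \cite{OAI}, whose hypotheses are shown there to bound the ranks of path stabilizers.

Several ideas are borrowed. Controlling ranks of path stabilizers through strong inertia is due to Linton \cite{LinA}. The use of $L^2$-homology to bound ranks of intersections follows Antol\'in--Jaikin-Zapirain \cite{AJ}. Playing long natural edges against bounded cancellation is the method of \cite{Mut}. The argument of \cite{OAI} also passes from a rank bound to finitely many persistent subgroups, and it also exploits cyclic stabilizers of diverging paths; it then uses currents, which we do not need. The new ingredients are the homological count in Section~\ref{sRank} and the finite expansion argument in Section~\ref{sBack}.

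The main outside results are Linnell's theorem for free groups, the Bestvina--Feighn combination theorem, and Mutanguha's theorem that atoroidal endomorphisms are hyperbolic. Case (b) and the corollary also use a theorem of Jaikin-Zapirain \cite{Jai}. No proof below relies on \cite{OAI}.

\section*{Prologue}

For $F\rtimes\Z$, the tree is a line and $r_n$ is constant. For $F\times F_2$ acting on the Cayley tree of $F_2$, the numbers $r_n$ grow exponentially, and $\bt>0$. The first part of the paper shows that unbounded growth can always be detected homologically.

Next let $F=F'*F''$, where both factors have rank two and carry the endomorphism $\theta:(a,b)\mapsto(ab,ba)$. Put $A=\theta(F')*F''$ and $\phi=\theta^{-1}*\theta$. Along the axis of $t$, a path of length $n$ has stabilizer $\theta^n(F')*F''$. These groups have constant rank but never stabilize. The factor $F''$ fixes an entire ray, and its behaviour is governed by an endomorphism. The Stallings graph of the other factor has very long edges, and these expand when we move backward along the path. The second part shows that bounded path rank always leads to these two kinds of behaviour.

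\section*{Definitions and conventions}

Throughout, $G$ is the fundamental group of a finite graph of word-hyperbolic groups with quasiconvex free edge groups, and $T$ is its Bass--Serre tree. Vertex groups may have torsion. The trivial group counts as cyclic. For a free group $H$, put $\rr(H)=\max\{\operatorname{rank}(H)-1,0\}$.

A \textbf{path} in $T$ is oriented and reduced, and $P_n$ is the $G$-set of paths of length $n$. Fix a $G$-invariant orientation $E\subset P_1$. The initial and terminal vertex maps are $\partial_0,\partial_1:P_1\to P_0$. The pointwise stabilizer of a subtree $Q$ is $G_Q$, and $G_{ee'}=G_e\cap G_{e'}$. A path of positive length is \textbf{thick} if its stabilizer is not cyclic. A ray or line is thick if all its finite subpaths are. An \textbf{$N$-tripod} is a union of three paths of length $N$ with a common origin and distinct first edges.

We often use that a tree isometry taking an oriented edge of a path to a different, coherently oriented, edge of that path is loxodromic, with both edges on its axis.

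Choose equivariantly, for each unoriented edge $e$, a Cayley tree $X_e$ of the free group $G_e$. For $1\ne H\le G_e$, the minimal subtree $X_e(H)$ is the union of the axes of elements of $H$. The translation length of $g\in G_e$ on $X_e$ is $|g|_e$. A \textbf{natural edge} of a tree is a maximal segment with no branch point in its interior.

We need three standard facts.

\medskip\noindent\textbf{(F1)} \emph{For each $n\ge1$, there are finitely many orbits of subtrees with $n$ edges and nontrivial stabilizer, and these stabilizers are finitely generated.}

Indeed, if $A,B$ are quasiconvex in a hyperbolic group, then $A\cap gBg^{-1}$ is quasiconvex, and it is infinite for only finitely many double cosets $AgB$ (see \cite{GMRS}). Apply this while adding one edge at a time. Finitely generated subgroups of edge groups are quasiconvex in the adjacent vertex groups.

\medskip\noindent\textbf{(F2)} \emph{There is $k\ge1$ such that, for any $e\in P_1$ and $x\in X_e$, at most $k$ paths $ee'$ satisfy $G_{ee'}\neq1$ and $x\in X_e(G_{ee'})$.}

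This holds because $G_e$ acts freely on $X_e$ and there are finitely many quotient graphs $G_{ee'}\backslash X_e(G_{ee'})$, all finite. In particular, $\Fix(g)\subset T$ has valence at most $k+1$ for $g\ne1$.

\medskip\noindent\textbf{(F3)} For all pairs of edges with $G_{ee'}\ne1$, choose $G$-equivariantly a map of vertex sets $f_{e,e'}:X_e\to X_{e'}(G_{ee'})$ that factors through the projection to $X_e(G_{ee'})$. \emph{It restricts to a quasi-isometry $X_e(G_{ee'})\to X_{e'}(G_{ee'})$. If $e'$ lies between $e$ and $e''$, then $f_{e',e''}f_{e,e'}$ is at bounded distance from $f_{e,e''}$ on $X_e(G_{ee''})$.}

By (F1), the constants depend only on the distances between the edges. So $f_{e,e'}$ takes segments and axes in $X_e(G_{ee'})$ within bounded Hausdorff distance of the corresponding segments and axes. We call this \textbf{bounded cancellation}. There is also $K\geq1$ with $|g|_{e'}\le K|g|_e$ for adjacent edges $e,e'$ fixed by $g$.

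\section*{Ranks of path stabilizers}

\subsection{Homology with weights}\label{sHom}

Let $\Z^{(E)}$ be the free abelian group, written multiplicatively, on symbols $z_e=z_{\bar e}$ for $e\in E$. Let $\U$ be the algebra of operators affiliated to the von Neumann algebra of $\Z^{(E)}\rtimes G$. We enlarge $G$ in this way so that homology can distinguish edges in the same orbit.

The following facts are in \cite[Chapters 6 and 8]{Luck}. The ring $\U$ is von Neumann regular, so kernels, images and cokernels of maps between finitely generated projective modules are finitely generated projective. Dimension is additive, and such a module of dimension zero is zero. Dimensions are unchanged by induction from a subgroup; in particular, $\dim H_i(H;\U)=b_i^{(2)}(H)$ for $H\le G$. Finally, $1-z$ is invertible in $\U$ when $z$ has infinite order. Hence the difference of two distinct elements of $\Z^{(E)}$ is invertible.

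For a $G$-set $P$, define the right $\U$-module
\[ V(P)=H_1(G;\Z[P]\otimes\U)\cong\bigoplus_{p\in G\backslash P}H_1(G_p;\U), \]
where $G$ acts diagonally. A map of $G$-sets induces a homomorphism, which we denote by the same letter. Put $M_n=V(P_n)$. These modules are finitely generated projective, and $\dim M_n=r_n$ for $n\ge1$.

If $P$ and $Q$ have finitely many orbits with nontrivial stabilizers, all free of finite rank, then the image of an induced map $V(Q)\to V(P)$ has \emph{integer} dimension. Indeed, over each orbit of $P$, the dimension is computed from kernels of finite matrices over $\Z G_p$. These have integer dimension by Linnell's theorem \cite{Linnell}.

A \textbf{weight} on $P$ is an equivariant function $z:P\to\Z^{(E)}$. It acts on $V(P)$ by $p\otimes u\mapsto p\otimes z(p)u$. Weights commute with one another. If $z(p)\ne z'(p)$ for all $p$, then $z-z'$ is invertible on $V(P)$. Weights pull back along $G$-maps, so the image of any induced map $V(Q)\to V(P)$ is invariant under all weights on $P$ and under these inverses. On $P_n$ we have the weights $z_i(e_1\cdots e_n)=z_{e_i}$.

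\begin{lem}\label{vdm}
Let $\pi:Q\to P$ and $p\mapsto e(p)\in P_1$ be $G$-maps. Suppose $Q$ has finitely many orbits with nontrivial stabilizers, all finitely generated. Let $z$ be a weight on $Q$ that is injective on each fibre of $\pi$. Choose $\kappa$ so that each edge of $X_{e(p)}$ lies in $X_{e(p)}(G_q)$ for at most $\kappa$ elements $q\in\pi^{-1}(p)$ with $G_q\neq1$. Then
\[ (\pi,\pi z,\dots,\pi z^{\kappa-1}):V(Q)\to V(P)^\kappa \]
is injective.
\end{lem}

\noindent Such a $\kappa$ always exists, as in (F2).

\begin{proof}
The group $G$ acts freely on the forests $X_P=\bigsqcup_pX_{e(p)}$ and $X_Q=\bigsqcup_{G_q\neq1}X_{e(\pi q)}(G_q)$. So $V(P)$ and $V(Q)$ are the modules of $1$-cycles in the coinvariants of $C_*(X_P)\otimes\U$ and $C_*(X_Q)\otimes\U$. Choose orbit representatives $(p,f)$ for the edges of $X_P$. Their preimages $(q,f)$ are orbit representatives for the edges of $X_Q$.

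If $\sum(q,f)\otimes u_{q,f}$ is in the kernel, then for each $(p,f)$ we have
\[ \sum_{q}z(q)^ju_{q,f}=0\qquad(0\le j<\kappa). \]
The sum has at most $\kappa$ terms, with distinct $z(q)$. The Vandermonde determinant is invertible in $\U$, so every $u_{q,f}$ vanishes.
\end{proof}

For $n\ge1$, let $Y_n^j\subset M_n$ be the image of $M_{n+2j}$ under the map that deletes $j$ edges at each end. For fixed $n$, these modules decrease with $j$ and have integer dimension. So they are eventually constant.

\subsection{Bounded path rank}\label{sRank}

Call a $G$-set \textbf{admissible} if it has finitely many orbits and its stabilizers are finitely generated and not cyclic. For an admissible set $Q$ with a $G$-map to $E$, let $W_Q\subset V(E)$ be the image of $V(Q)$. For $W\subset V(E)$, write $\partial W=\partial_0W+\partial_1W\subset M_0$. The splitting satisfies the \textbf{dimension inequality} if
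\[ \dim W_Q\le\dim\partial W_Q\qquad\text{for every such }Q. \]

\begin{lem}\label{mv}
Hypothesis (a) implies the dimension inequality.
\end{lem}
\begin{proof}
Since the edge groups are free, the chain complex of $T$ gives an exact sequence
\[ 0\to\bigoplus_{v\in G\backslash P_0}H_2(G_v;\U)\to H_2(G;\U)\to V(E)\xrightarrow{\partial_1-\partial_0}M_0. \]
Under either form of (a), the kernel of $\partial_1-\partial_0$ has dimension zero. So this map embeds $W_Q$ in $\partial W_Q$.
\end{proof}

The next proposition is the heart of the first part. Its model is an elementary fact: a finite graph with all valences at least two, and with no more edges than vertices, is a union of circles.

\begin{prop}\label{rank}
The dimension inequality implies bounded path rank.
\end{prop}
\begin{proof}
Choose $j$ with $Y_1^j=Y_1^{j+1}$, and put $W=Y_1^j$ and $Y=Y_2^j$. Define $a,b:P_2\to P_1$ by $a(ee')=e$ and $b(ee')=\bar e'$. Write $z$ for the weight $e\mapsto z_e$ on $P_1$. Then
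\[ \partial_1a=\partial_1b,\qquad za=az_1,\qquad zb=bz_2. \]
Both $aY$ and $bY$ lie between $Y_1^{j+1}$ and $Y_1^j$, so $aY=bY=W$.

Let $Q$ be the set of thick paths of length $2j+1$ whose middle edge is in $E$. Then $W$ is the direct sum of $W_Q$ and its reversal, and $\partial_1W=\partial W_Q$. The dimension inequality gives $\dim W\le2\dim\partial_1W$. So $Z=\ker(\partial_1|_W)$ satisfies
\[ \dim Z\le\dim\partial_1W. \]
For $y\in Y$ we have $(a-b)y\in Z$ and
\begin{equation}\label{twist}
\partial_1z(a-b)y=\partial_1a(z_1-z_2)y.
\end{equation}
Since $z_1-z_2$ is an automorphism of $Y$, the map $\partial_1z:Z\to\partial_1W$ is onto. By the dimension bound, it is also injective.

\begin{claim}
The maps $a$ and $b$ have the same kernel on $Y$.
\end{claim}
Suppose $ay=0$, and put $y'=(z_1-z_2)^{-1}y\in Y$. By \eqref{twist} and injectivity, $ay'=by'$. As $az_1y=zay=0$, the same argument gives $az_1y'=bz_1y'$. Hence
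\[ by=bz_1y'-bz_2y'=zay'-zby'=0. \]
Reversing paths exchanges $a$ and $b$, which proves the claim.

\medskip
Let $\pi_i:P_n\to P_1$ record the $i$th edge. Restriction to two consecutive edges maps $Y_n^j$ into $Y$. By the claim, all the $\pi_i$ have the same kernel on $Y_n^j$. The kernel of $\pi_i$ is $z_i$-invariant, so this common kernel is invariant under $z_1z_2^2\cdots z_n^n$. This weight is injective on the fibres of $\pi_1$. Lemma~\ref{vdm} now shows that the common kernel is zero. Thus $\dim Y_n^j\le r_1$ for every $n\geq1$.

Finally, factor $M_{n+2j}\to M_n$ into $2j$ maps, each deleting one end edge. Apply Lemma~\ref{vdm} to each of them, taking $e(p)$ to be the surviving end edge and $z$ the weight of the deleted edge. By (F2) we may take $\kappa=k$. The successive images of $M_{n+2j}$ are invariant under weights, so the dimension of each is at most $k$ times that of the next. Therefore $r_{n+2j}\le k^{2j}r_1$ for all $n\ge1$.
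\end{proof}

\begin{prop}\label{tripod}
If the splitting has bounded path rank, then there is $N$ such that every $N$-tripod has cyclic stabilizer.
\end{prop}
\begin{proof}
Let $Y_n$ be the eventual value of $Y_n^j$. Deleting the last edge maps $Y_{n+1}^j$ onto a module between $Y_n^{j+1}$ and $Y_n^j$. So it maps $Y_{n+1}$ onto $Y_n$. The dimensions are bounded integers, so $Y_{n+1}\to Y_n$ is an isomorphism for some $n$. Choose $j$ with $Y_{n+1}=Y_{n+1}^j$, and put $N=n+j$.

Let $Q$ be an orbit of $N$-tripods with ordered legs. Define $\alpha,\beta:Q\to P_{n+1}$ as follows: travel $n$ edges along the first leg into the centre, then take one edge of the second leg for $\alpha$, or of the third leg for $\beta$. Both maps send $V(Q)$ into $Y_{n+1}$, and they agree after the last edge is deleted. Hence $\alpha=\beta$ on $V(Q)$.

Let $z'$ and $z''$ be the weights on $Q$ given by the first edges of the second and third legs. Then
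\[ \alpha z'=z_{n+1}\alpha=z_{n+1}\beta=\beta z''=\alpha z''. \]
Since $z'-z''$ is invertible, $\alpha=0$. Numbering the edges of a tripod equivariantly gives an injective weight $\prod_i z_{e_i}^i$ on $Q$. So $V(Q)=0$ by Lemma~\ref{vdm}, and the stabilizers are cyclic.
\end{proof}

\subsection{Subgroups of positive Euler characteristic}\label{sEuler}

This section is needed only for case (b) and the corollary. We use the following form of Jaikin-Zapirain's $L^2$-subgroup rigidity theorem.

\begin{thm}[{\cite[Theorem~1.1 and its corollaries]{Jai}}]\label{jai}
Let $H$ be a nontrivial finitely generated subgroup of a finite rank free group $F$, and let $\iota:H_1(H;\U(F))\to H_1(F;\U(F))$ be the induced map.
\begin{enumerate}
\item $H$ lies in a finitely generated subgroup $\tilde H\le F$ with $\rr(\tilde H)=\dim\operatorname{im}\iota$.
\item $\iota$ is injective if and only if $H$ is compressed. In that case, $H\cap gHg^{-1}$ is cyclic for every $g\in F\setminus H$.
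\end{enumerate}
\end{thm}

\noindent Here $\tilde H$ is the $L^2$-closure of $H$, and the last assertion is a case of strong inertia. By (1), $\iota\ne0$ when $H$ is not cyclic.

Assume for the rest of this section that the vertex groups are free.

\begin{lem}\label{closure}
Every admissible set $Q$ over $P_0$ maps, over $P_0$, to an admissible set $B$ such that $V(B)\to M_0$ is injective and has the same image as $V(Q)$.
\end{lem}
\begin{proof}
Work over one orbit of vertices, with $F=G_v$. Let $H_1,\dots,H_s\le F$ be stabilizers of orbit representatives of $Q$ over $v$. Let $d$ be the dimension of the image of $\bigoplus_iH_1(H_i;\U)$ in $H_1(F;\U)$.

In $F^*=F*\langle x_1,\dots,x_s\rangle$, the groups $x_iH_ix_i^{-1}$ generate their free product $H$. With coefficients in $\U(F^*)$, the map $\bigoplus_iH_1(H_i)\to H_1(H)$ has cokernel of dimension $s-1$. Conjugate subgroups have the same image in $H_1(F^*)$, so the image of $H_1(H)$ has dimension at most $d+s-1$. By Theorem~\ref{jai}, $H\le\tilde H$ with $\rr(\tilde H)\le d+s-1$.

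Consider the based Stallings graph of $\tilde H$ and its $s$ edges labelled $x_i$ that leave the basepoint. Let $\Delta_1,\dots,\Delta_l$ be those components of the $F$-labelled subgraph that contain their terminal vertices. Each $H_i$ is conjugate in $F$ into the corresponding $\pi_1(\Delta_j)$. The $\Delta_j$, the $s$ edges and the basepoint form a connected subgraph, so
\[ \sum_j\rr(\pi_1\Delta_j)+s-1\le\rr(\tilde H)\le d+s-1. \]
Take $B=\bigsqcup_jG/\pi_1(\Delta_j)$. Then $\dim V(B)\le d$, and the image of $V(B)$ contains the $d$-dimensional image of $V(Q)$. Both assertions follow.
\end{proof}

\begin{prop}\label{euler}
Hypothesis (b) implies the dimension inequality.
\end{prop}
\begin{proof}
Suppose the inequality fails. Choose a violating set $Q$ for which $W=W_Q$ has the largest possible dimension. If $Q'$ is admissible over $E$, then
\begin{equation}\label{sat}
\partial_0W_{Q'}\subset\partial W\ \text{ or }\ \partial_1W_{Q'}\subset\partial W\quad\Longrightarrow\quad W_{Q'}\subset W.
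\end{equation}
Indeed, $\partial(W+W_{Q'})/\partial W$ is then a quotient of $(W+W_{Q'})/W$, so $Q\sqcup Q'$ also violates the inequality.

Map $Q\sqcup Q$ to $P_0$ using $\partial_0$ on one copy and $\partial_1$ on the other. By Lemma~\ref{closure}, this map factors through an admissible set $B$ such that $V(B)$ maps isomorphically onto $\partial W$. A $G$-map over $P_0$ between two such sets is onto, since it is an isomorphism on $V$. In any sequence of such maps, the number of orbits stabilizes. So do the stabilizers, since ascending chains of bounded rank in a free group are eventually constant \cite{Tak}. We may therefore choose $B$ so that every map from $B$ to another such set is a bijection.

\begin{claim}
If $H\le G_v$ is finitely generated and not cyclic, and $V(G/H)$ maps into $\partial W$, then $H$ fixes exactly one element of $B$ over $v$.
\end{claim}
For existence, apply Lemma~\ref{closure} to $B\sqcup G/H$ and use the choice of $B$. Suppose $H$ fixes $b$ and $b'$ over $v$. The two resulting maps $V(G/H)\to V(B)$ agree, since $V(B)$ embeds in $M_0$, and they are nonzero by Theorem~\ref{jai}(1). So $b$ and $b'$ are in the same orbit. Theorem~\ref{jai}(2), applied to $G_b\le G_v$, gives $b=b'$.

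\medskip
Let $\tilde E$ be the set of pairs $(e,b)\in P_1\times B$ such that $b$ lies over $\partial_0e$ and $G_e\cap G_b$ is not cyclic. It is admissible, by the facts used for (F1). Apply \eqref{sat} to its positively oriented part $\tilde E^+$ and to the reversal of its negatively oriented part. We find that the claim applies to $G_e\cap G_b$ at the vertex $\partial_1e$. So this group fixes a unique $b'\in B$ over $\partial_1e$. By uniqueness, $(e,b)\mapsto(\bar e,b')$ is an involution of $\tilde E$.

We have constructed a $G$-graph with vertex set $B$ and oriented edge set $\tilde E$. It immerses in $T$, so it is a forest. The stabilizers of its components are finite graphs of noncyclic finite rank free groups. The map $Q\to E$ factors through $\tilde E^+$. So the Euler characteristics of these stabilizers, summed over orbits of components, total
\[ \dim V(\tilde E^+)-\dim V(B)\ge\dim W-\dim\partial W>0. \]
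This contradicts (b).
\end{proof}

\section*{Interlude}

Homology plays no further role. In Sections~\ref{sCyc}--\ref{sBack} and Proposition~\ref{flare}, we make the following assumptions:
\begin{enumerate}
\item there is an integer $R\ge1$ with $r_n\le R$ for all $n\geq1$;
\item $G$ has no $BS(1,n)$ subgroup with $n\ge1$.
\end{enumerate}
We fix $N$ as in Proposition~\ref{tripod}.

For a thick path $p$ with first edge $e$, write $X_p=X_e(G_p)$. Let $\Gamma_n$ be the disjoint union of the core graphs $G_p\backslash X_p$ over the orbits of thick paths of length $n$. Every component has rank at least two, and $-\chi(\Gamma_n)=r_n$. Hence \emph{$\Gamma_n$ has first Betti number at most $2R$, at most $2R$ branch points, and at most $3R$ natural edges.}

We will find a fixed finite graph inside $\Gamma_n$, coming from subgroups that fix rays. Loops that stay mostly in this graph flare by Mutanguha's theorem. Every visit far from it forces expansion in the backward direction. Paths that are not thick are handled by the three lemmas of the next section.

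\section*{Geometry of graphs of groups}

\subsection{Cyclic stabilizers}\label{sCyc}

Versions of the first lemma are well known; compare \cite{LinA,OAI}.

\begin{lem}\label{comm}
If $g\ne1$ fixes an edge of $T$, then no loxodromic element commensurates $\langle g\rangle$.
\end{lem}
\begin{proof}
Suppose $t$ does. The subtree $\bigcup_{i\ge1}\Fix(g^i)$ is $t$-invariant, so it contains the axis of $t$. Take an edge $e$ on the axis and a power $g'\neq1$ of $g$ that fixes $e$, $te$ and $t^2e$. Let $\langle c_0\rangle$ be the centralizer of $g'$ in the free group $G_e$. For $i=1,2$, the element $c_i=t^ic_0t^{-i}$ generates a maximal cyclic subgroup of $G_{t^ie}$ commensurable with $\langle g'\rangle$. So it generates the centralizer of $g'$ there.

If $c_0c_2$ is loxodromic, then $\langle c_0c_2,g'\rangle\cong\Z^2$, which is excluded. So $\Fix(c_0)$ meets $\Fix(c_2)$, and their union contains $te$. Thus $c_0$ or $c_2$ lies in $\langle c_1\rangle$. For one of $s=t^{\pm2}$, we get $s^{-1}c_1s=c_1^n$ with $n\ge1$. Every element of $BS(1,n)$ can be written as $s^ic_1^ls^{-j}$. This is trivial in $G$ only if $i=j$ and $l=0$, because $s$ is loxodromic and $c_1$ is elliptic of infinite order. So $BS(1,n)$ embeds, a contradiction.
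\end{proof}

\begin{lem}\label{few}
For each $a$ there is $B(a)$ with the following property. For any $g\ne1$ and any path $p$, at most $B(a)$ edges of $p$ lie in a subtree of $\Fix(g)$ that has at most $a$ edges and a cyclic stabilizer.
\end{lem}
\begin{proof}
Let $B(a)$ be the number of orbits of pairs $(Q,e)$, where $Q$ is a subtree with at most $a$ edges and nontrivial stabilizer, and $e$ is an oriented edge of $Q$. If the bound fails, then $t(Q,e)=(Q',e')$ for two of the subtrees in question, with $e\ne e'$ oriented along $p$. So $t$ is loxodromic. Both $g$ and $tgt^{-1}$ lie in the cyclic group $G_{Q'}$, contradicting Lemma~\ref{comm}.
\end{proof}

Let $p^\circ$ denote the path $p$ with $N$ edges deleted at each end.

\begin{lem}\label{roots}
There is $D\ge1$ such that, if $g\ne1$ fixes a path $p$, $e$ is an edge of $p^\circ$, and $c$ generates the centralizer of $g$ in $G_e$, then $c^D$ fixes $p^\circ$.
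\end{lem}
\begin{proof}
Let $e',e''$ be adjacent edges of $p^\circ$, in either order, and let $C',C''$ be the centralizers of $g$ in their stabilizers. The cyclic group $C'$ preserves $\Fix(g)$, and the stabilizer of $e''$ in $C'$ is $C'\cap C''$. So $[C':C'\cap C'']\le k$ by (F2).

If the index exceeds one, take $c'\in C'$ moving $e''$. Then $p\cup c'p\subset\Fix(g)$ contains an $N$-tripod through $e'$ and $e''$. By Proposition~\ref{tripod} and Lemma~\ref{few}, this happens at no more than $B(3N)$ vertices of $p^\circ$. So $D=(k!)^{B(3N)}$ works.
\end{proof}

\subsection{Persistent rays}\label{sRays}

A ray $\xi$ is \textbf{persistent} if it is thick and $G_\xi\ne1$. If $e$ is its first edge, write $X_\xi=X_e(G_\xi)$. Let $S$ be the disjoint union of the graphs $G_\xi\backslash X_\xi$ over the orbits of persistent rays. The next lemma is a variant of Takahasi's theorem on descending chains of bounded rank \cite{Tak}.

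\begin{lem}\label{finite}
The graph $S$ is finite. For each $L\geq0$ there is $n$ such that distinct persistent rays $\xi,\xi'$ with the same first $n$ edges satisfy $d(X_\xi,X_{\xi'})>L$.
\end{lem}
\begin{proof}
Truncating rays gives compatible maps $S\to\Gamma_n$. Suppose cells $(\xi,x)$ and $(\xi',x')$ have the same image for every $n$. Then for each $n$, some $g_n$ takes $x$ to $x'$ and the first $n$ edges of $\xi$ to those of $\xi'$. Edge groups act freely on their trees, so $g_n$ does not depend on $n$. The two cells are therefore equal in $S$.

It follows that every finite subgraph of $S$ embeds in some $\Gamma_n$, and so has first Betti number at most $2R$. The graph $S$ is a union of immersed loops, and a proper inclusion of finite core graphs increases the first Betti number. Hence $S$ is finite.

In particular, each vertex of $X_e$ lies in $X_\xi$ for only finitely many persistent rays $\xi$ starting with $e$. So there are finitely many orbits of pairs $\xi\ne\xi'$ with a common first edge and $d(X_\xi,X_{\xi'})\le L$. Take $n$ larger than the length of the common part of each such pair.
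\end{proof}

\begin{lem}\label{fork}
There is $N'\ge N$ with the following property. If two thick paths of length $2N'$ share exactly their first $N'$ edges, then their stabilizers intersect trivially.
\end{lem}
\begin{proof}
Otherwise, for every $s>N$ there are thick paths $q_s,q_s'$ of length $2s$ that share exactly their first $s$ edges and are fixed by some $g_s\ne1$. By (F1), after translating and passing to a subsequence, the central $N$-tripod $Q$ of $q_s\cup q'_s$ is independent of $s$, and so is the last common edge $e$. The group $G_Q$ is infinite cyclic. So all the $g_s$ have the same centralizer $\langle c\rangle$ in $G_e$.

By Lemma~\ref{roots}, $c^D$ fixes $q_s^\circ$ and $(q_s')^\circ$ for all $s$. Since $\Fix(c^D)$ is locally finite, a subsequence converges to two distinct thick lines that share a ray and are fixed by $c^D$. Starting far out on the common ray, we obtain distinct persistent rays $\xi,\xi'$ with an arbitrarily long common initial path. Both $X_\xi$ and $X_{\xi'}$ contain the axis of $c^D$. This contradicts Lemma~\ref{finite}.
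\end{proof}

The earlier statements remain true when $N$ is increased, so we now assume $N=N'$. We record a consequence: there is a constant $C_0$ such that
\begin{equation}\label{overlap}
\operatorname{diam}\bigl(X_e(G_q)\cap X_e(G_{q'})\bigr)<C_0
\end{equation}
whenever thick paths $q,q'$ of length $2N$ share exactly their \emph{last} $N$ edges and $e$ is their first common edge. Indeed, $G_q\cap G_{q'}=1$ by the lemma applied to the reversed paths. So the vertices of the intersection inject into the product of the two quotient graphs, whose sizes are bounded by (F1).

\begin{lem}\label{short}
For each $L$ there is $n(L)$ with the following property. Suppose $h\ne1$ fixes a thick path $p$ of length at least $n(L)$, with first edge $e$, and $|h|_e\le L$. Then $h$ fixes a persistent ray that begins with all but the last $N$ edges of $p$.
\end{lem}
\begin{proof}
There are finitely many orbits of pairs $(e,h)$ with $|h|_e\le L$, so we may fix one. The thick paths in $\Fix(h)$ starting with $e$ form a locally finite rooted tree. By K\"onig's lemma, every sufficiently long such path $p$ shares its first $N$ edges with a thick ray in $\Fix(h)$. By Lemma~\ref{fork}, this ray cannot leave $p$ while $N$ or more edges of $p$ remain.
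\end{proof}

We now use the theorem of Mutanguha, which is due to Brinkmann for automorphisms. Here $\|\cdot\|$ is cyclically reduced length in a fixed basis.

\begin{thm}[{\cite[section ``Hyperbolic endomorphisms'']{Mut}}]\label{mut}
Let $\phi$ be an injective endomorphism of a free group $F$ of finite rank at least two. Suppose $\phi^i(h)$ is never conjugate to $h$ for $h\ne1$ and $i\ge1$. Then there is $l\ge1$ such that $2\|\phi^l(h)\|\le\max\{\|h\|,\|\phi^{2l}(h)\|\}$ for all $h\in F$.
\end{thm}

\begin{lem}\label{rayflare}
There is $m\ge1$ such that $6|h|_{e_m}\le|h|_{e_0}+|h|_{e_{2m}}$ for every persistent ray $\xi=e_0e_1\cdots$ and every $h\in G_\xi$.
\end{lem}
\begin{proof}
There are finitely many orbits of persistent rays, so it suffices to prove the inequality for one ray $\xi$ and all large $m$. Subrays of $\xi$ are persistent. Hence there are $j\geq0$, $a\ge1$ and $t\in G$ with $te_i=e_{i+a}$ for all $i\ge j$. Let $H\ge G_\xi$ be the stabilizer of $e_je_{j+1}\cdots$. It is finitely generated by Lemma~\ref{finite}. The formula $\phi(h)=t^{-1}ht$ defines an injective endomorphism of $H$, and $|\phi^i(h)|_{e_j}=|h|_{e_{j+ia}}$.

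For $i\ge1$ and $u\in H$, the element $t^iu$ takes $e_j$ to $e_{j+ia}$, so it is loxodromic. By Lemma~\ref{comm}, $H$ is not cyclic and $\phi$ satisfies the hypothesis of Theorem~\ref{mut}. Iterating its conclusion gives
\[ 2^i\|\phi^{il}(h)\|\le\max\{\|h\|,\|\phi^{2il}(h)\|\}. \]
On $H$, the functions $\|\cdot\|$ and $|\cdot|_{e_j}$ have bounded ratio. For $i=\lfloor m/al\rfloor$, the edges $e_0,e_m,e_{2m}$ are at bounded distance from $e_j,e_{j+ial},e_{j+2ial}$ respectively. So $2^i|h|_{e_m}\le C(|h|_{e_0}+|h|_{e_{2m}})$, with $C$ independent of $m$ and $h$.
\end{proof}

\subsection{Backward expansion}\label{sBack}

Given a path $q=\cdots e_{-1}e_0e_1\cdots$, write $q[i,j)=e_i\cdots e_{j-1}$, and let $G_{[i,j)}$ be the stabilizer of this subpath. Abbreviate $|g|_i=|g|_{e_i}$, and let $A_i(g)$ be the axis of $g$ in $X_{e_i}$. A vertex $x\in X_{e_0}$ is \textbf{$(L,n)$-deep} if $d(x,hx)>L$ for all $1\ne h\in G_{[0,n)}$.

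The next proposition says that two axes which overlap near a deep vertex have the same past in $T$, and continue to meet throughout that past. It is essential that $L_0$ does not depend on $n$ or $j$.

\begin{prop}\label{rigid}
There is $L_0$ such that the following holds for all integers $L\ge L_0$, $n\ge N$ and $j\ge0$. Suppose $g\ne1$ fixes a thick path $q=q[-j-N-3R,\,n+3R)$. Let $x\in A_0(g)$ be $(L,n)$-deep, and let $I\subset A_0(g)$ be the segment of radius $L$ about $x$. Then there is a vertex $y\in X_{e_{-j}}$ such that every $u\in G_{[0,n+3R)}$ with $uI\subset A_0(g)$ fixes $e_{-j}$ and satisfies $uy\in A_{-j}(g)$.
\end{prop}
\begin{proof}
A \emph{state} is a pair $(p,J)$, where $p$ is a thick path of length $n+3R$ and $J$ is a natural edge of $X_p$. There are at most $3R$ orbits of states. Note that a line in $X_p$ containing one edge of $J$ contains all of $J$.

Suppose $p'$ is obtained from $p$ by prefixing an edge $e'$ and deleting the last edge. Write $(p,J)\to(p',J')$ if the following holds:
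\begin{quote}
whenever $g'\ne1$ fixes a thick path $q'$ obtained by prefixing $N$ edges to $p$, and its axis in $X_p$ contains $J$, the edge of $q'$ preceding $p$ is $e'$ and the axis of $g'$ in $X_{p'}$ contains $J'$.
\end{quote}
This relation is $G$-invariant. For $0\le i\le3R$, put $p_i=q[-i,\,n+3R-i)$. Each $p_i$ contains $q[0,n)$.

\begin{claim}
For a suitable $L_0$, there is a chain $(p_0,J_0)\to\cdots\to(p_{3R},J_{3R})$ in which $J_0$ shares an edge with $I$.
\end{claim}

In the proof of the claim, implied constants depend only on the splitting. This is because we use (F3) only for edges at distance at most $3R$.

For a vertex $w\in A_0(g)$, put $w_0=w$. For $1\le i\le3R$, let $w_i$ be the projection of $f_{e_0,e_{-i}}(w)$ to $A_{-i}(g)$. Each map $w\mapsto w_i$ is a uniform quasi-isometry of lines, and $w_{i+1}$ is at distance $O(1)$ from $f_{e_{-i},e_{-i-1}}(w_i)$. By bounded cancellation, there is a uniform integer $C>C_0$ with the following property. If $g'$ fixes $e_{-i-1}e_{-i}$ and $A_{-i}(g')$ contains the segment of radius $C$ about $w_i$ in $A_{-i}(g)$, then $A_{-i-1}(g')$ contains the segment of radius $1$ about $w_{i+1}$ in $A_{-i-1}(g)$.

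Call $w$ \emph{good} if no $w_i$ is within $C$ of a branch point of $X_{p_i}$. Suppose $w$ is good, and let $J_i$ be the natural edge of $X_{p_i}$ containing $w_i$. We check that $(p_i,J_i)\to(p_{i+1},J_{i+1})$. Given $g'$ and $q'$ as in the definition, the axes of $g$ and $g'$ share $J_i$, which is longer than $C_0$. By \eqref{overlap}, the edge of $q'$ preceding $p_i$ is $e_{-i-1}$. By the choice of $C$, the axis $A_{-i-1}(g')$ contains an edge of $J_{i+1}$, and hence all of it.

It remains to find a good vertex in the interior of $I$. Consider the vertices $w\in A_0(g)$ within distance $\ell$ of $x$, where $\ell\ge1$ will be chosen shortly. Fix $i$, and suppose more than $2R$ branch points of $X_{p_i}$ lie within $C$ of the corresponding vertices $w_i$. Two of them are in the same $G_{p_i}$-orbit. So some $1\ne h\in G_{p_i}\le G_{[0,n)}$ moves $f_{e_0,e_{-i}}(x)$ by $O(\ell)$. By equivariance, it also moves $x$ by $O(\ell)$. This contradicts the depth of $x$ if $L_0$ is large compared with $\ell$.

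Thus at most $2R$ branch points matter for each $i$, and each of them rules out $O(1)$ vertices $w$. The number of vertices ruled out is therefore bounded independently of $\ell$. Choose $\ell$ larger than this bound, and then choose $L_0>\ell$ as above. This proves the claim.

\medskip
Two of the $3R+1$ states in the chain lie in the same orbit. Repeating translates of the part between them, we obtain an infinite chain starting at $(p_0,J_0)$. Let $(p^*,J^*)$ be the state reached after $j$ steps, and let $y$ be a vertex of $J^*$.

Take $u$ as in the statement. The element $u^{-1}gu$ fixes the thick path $u^{-1}q$, which ends with $p_0$. Its axis contains $I$, and hence $J_0$. Applying the $j$ arrows in turn shows that $u^{-1}e_{-j}$ is the first edge of $p^*$, and that the axis of $u^{-1}gu$ in $X_{p^*}$ contains $J^*$. The case $u=1$ shows that the first edge of $p^*$ is $e_{-j}$. So $u$ fixes $e_{-j}$, and $uy\in A_{-j}(g)$.
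\end{proof}

\begin{prop}\label{thick}
There is $M$ such that, if $g\neq1$ fixes a thick path of length $2M+1$ with middle edge $e$, then $|g|_{e'}\ge2|g|_e$ for some edge $e'$ of the path.
\end{prop}
\begin{proof}
We choose constants in order. Take $m$ from Lemma~\ref{rayflare}. Since $S$ is finite, there is $L\ge L_0$ such that, for every persistent ray $\xi$, each vertex of $X_\xi$ is moved at most $L$ by a nontrivial element of $G_\xi$. Choose $n\ge n(L)$ so that $n-N>2m$, and so that distinct persistent rays with the same first $n-N$ edges satisfy $d(X_\xi,X_{\xi'})>2L+1$.

Let $g\ne1$ fix a thick path $q=q[-j-N-3R,\,n+3R+N)$, where the constant $j$ is chosen in Step~2. \emph{Deep} now means $(L,n)$-deep, and all other vertices are \emph{shallow}. Depth is $G_{[0,n)}$-invariant. Let $\omega$ be the number of $\langle g\rangle$-orbits of deep vertices on $A_0(g)$.

\medskip\noindent\emph{Step 1: there is $C_1$, independent of $g$, $q$ and $j$, such that}
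\begin{equation}\label{defect}
6|g|_m\le|g|_0+|g|_{2m}+C_1\omega.
\end{equation}

Write $f_i=f_{e_0,e_i}$. For vertices $x,x'\in X_{e_0}(G_{e_0e_{2m}})$ and for $h\in G_{e_0e_{2m}}$, put
\begin{align*}
\delta(x,x')&=d(x,x')+d(f_{2m}x,f_{2m}x')-6\,d(f_mx,f_mx'),\\
\delta(h)&=|h|_0+|h|_{2m}-6|h|_m.
\end{align*}
By (F3), $|\delta(x,x')|=O(d(x,x')+1)$. By bounded cancellation, $\delta$ is additive up to $O(1)$ when a segment is cut in two, and $\delta(x,hx)=\delta(h)+O(1)$ for $x\in A_0(h)$.

Suppose $[x,x']\subset X_\xi$, where $\xi$ is a persistent ray beginning with $q[0,n-N)$. Any reduced path in the finite core graph $S$ extends by a bounded amount to an immersed loop. So there is $h\in G_\xi$ with $x\in A_0(h)$, $x'\in[x,hx]$ and $d(x',hx)=O(1)$. Lemma~\ref{rayflare} gives $\delta(h)\ge0$. Hence $\delta(x,x')\ge-O(1)$.

Now suppose all the vertices of a segment $[x,x']\subset A_0(g)$ are shallow. A shallow vertex is within $L$ of the axis of some $1\ne h\in G_{[0,n)}$ with $|h|_0\le L$. By Lemma~\ref{short}, it is within $L$ of $X_\xi$ for a persistent ray $\xi$ beginning with $q[0,n-N)$. By the choice of $n$, adjacent shallow vertices give the same ray. So $[x,x']$ lies in one tree $X_\xi$, apart from pieces of length at most $L$ at its ends. Again $\delta(x,x')\ge-O(1)$.

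For $x\in A_0(g)$ and $s\ge1$, the segment $[x,g^sx]$ is a concatenation of $O(s\omega+1)$ shallow segments and single edges. Therefore $s\,\delta(g)\ge-C_1(s\omega+1)$ for a uniform $C_1$. Dividing by $s$ and letting $s\to\infty$ gives \eqref{defect}.

\medskip\noindent\emph{Step 2: for a suitable $j$, independent of $g$ and $q$, we have $|g|_{-j}\ge C_1\omega$.}

Put $p=q[0,n+3R+N)$. By (F1), the number of $G_p$-orbits of oriented segments of length $2L$ in $X_p$ is at most a uniform constant $\beta$. Set $j=n(C_1\beta)$, using Lemma~\ref{short}.

We may assume $\omega>0$. Orient $A_0(g)$. By the pigeonhole principle, there is a deep vertex $x\in A_0(g)$, with segment $I\subset A_0(g)$ of radius $L$ about it, such that
\[ \Sigma=\{u\in G_p: u\text{ maps }I\text{ into }A_0(g)\text{ preserving orientation}\} \]
contains at least $\omega/\beta$ cosets $\langle g\rangle u$. Let $y$ be given by Proposition~\ref{rigid}.

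Take distinct $u,u'\in\Sigma$, and put $h=u'u^{-1}$. This element takes $uI$ to the different, coherently oriented, segment $u'I$. So $A_0(h)$ contains the deep vertex $ux$. By Proposition~\ref{rigid}, $h$ fixes $q[-j,\,n+3R+N)$.

Suppose $|h|_{-j}\le C_1\beta$. By Lemma~\ref{short}, $h$ fixes a persistent ray beginning with $q[-j,n)$. Let $\xi$ be its subray starting with $e_0$. Then $ux\in X_\xi$ and $G_\xi\le G_{[0,n)}$. So $ux$ is shallow by the choice of $L$, a contradiction.

Consequently $d(uy,u'y)\ge|h|_{-j}>C_1\beta$. Thus $\Sigma y$ is a $g$-invariant, $C_1\beta$-separated subset of $A_{-j}(g)$ with at least $\omega/\beta$ orbits. This gives $|g|_{-j}\ge C_1\omega$.

\medskip
Together, the two steps give $6|g|_m\le|g|_0+|g|_{2m}+|g|_{-j}$. One of the three terms is at least $2|g|_m$. Index the given path so that its middle edge is $e_m$, and take $M=m+j+n+3R+N$.
\end{proof}

\subsection{Annuli flaring}\label{sFlare}

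We now remove the thickness assumption.

\begin{prop}\label{flare}
There is $m\ge1$ such that $3|g|_0\le\max\{|g|_{-m},|g|_m\}$ whenever $g$ fixes a path $e_{-m}\cdots e_m$.
\end{prop}
\begin{proof}
We first find $M'$ such that, if $g\ne1$ fixes $q=e_{-M'}\cdots e_{M'}$, then $|g|_i\ge2|g|_0$ for some $i$. Call an index $i$ \emph{regular} if $e_{i-M}\cdots e_{i+M}$ is a thick subpath of $q$. If $0$ is regular, Proposition~\ref{thick} applies.

Otherwise, the stabilizer of $e_{-M}\cdots e_M$ is infinite cyclic. By (F1), its generator has translation length at most a uniform constant $C_2$ on $X_{e_0}$. Write $g=c^s$ with $s\geq1$, where $c$ generates the centralizer of $g$ in $G_{e_0}$. Then $|g|_0\le sC_2$. By Lemma~\ref{roots}, $c^D$ fixes $q^\circ$. So for every edge $e_i$ of $q^\circ$,
\[ |g|_i=\frac sD\,|c^D|_i\ge\frac sD\ge\frac{|g|_0}{C_2D}. \]
Choose $a$ with $2^a\ge2C_2D$. By Lemma~\ref{few}, at most $B(2M+1)$ indices with $|i|\le M'-M$ fail to be regular. If $M'$ is large, then $q^\circ$ contains $2aM+1$ consecutive regular indices. Start at the middle one and apply Proposition~\ref{thick} $a$ times. We reach an index $i$ with $|g|_i\ge2|g|_0$, as required.

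Now let $g\neq1$ fix $e_{-m}\cdots e_m$. Starting at $0$, we can repeatedly double the translation length by moving at most $M'$ edges, until we are within $M'$ of an end. This process stops because the lengths increase, and it takes at least $m/M'-1$ steps. So
\[ \max\{|g|_{-m},|g|_m\}\ge2^{m/M'-1}K^{-M'}|g|_0. \]
The factor on the right exceeds $3$ for large $m$.
\end{proof}

Realize $G$ by a finite graph of finite complexes whose edge spaces are the roses $G_e\backslash X_e$. An essential annulus of length $2m$ lifts to a path $e_{-m}\cdots e_m$ in $T$, an element $g\ne1$ fixing it, and basepoints $x_i\in X_{e_i}$, which we may take to be vertices. Its rings have lengths $\ell_i=d(x_i,gx_i)$. It is \emph{$\rho$-thin} if consecutive basepoints are joined through the intervening vertex space by paths of length at most $\rho$.

\begin{thm}[Bestvina--Feighn \cite{BF}]\label{bf}
Suppose the vertex groups are hyperbolic and the edge groups are quasi-isometrically embedded in them. Suppose there are $\lambda>1$ and $m\ge1$ with the following property: for each $\rho$ there is $H(\rho)$ such that every $\rho$-thin essential annulus of length $2m$ with $\ell_0\ge H(\rho)$ satisfies $\lambda\ell_0\le\max\{\ell_{-m},\ell_m\}$. Then $G$ is word-hyperbolic.
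\end{thm}

\begin{thm}\label{comb}
Let $G$ be the fundamental group of a finite graph of word-hyperbolic groups with quasiconvex free edge groups and bounded path rank. Then $G$ is word-hyperbolic if and only if no $BS(1,n)$ with $n\ge1$ embeds in $G$.
\end{thm}
\begin{proof}
The forward implication is classical. For the converse, take $m$ from Proposition~\ref{flare} and fix $\rho$. The universal cover of the graph of spaces is locally finite and cocompact. So there are finitely many orbits of $\rho$-thin sequences $(e_i,x_i)_{|i|\le m}$. Fix one whose path $p$ has nontrivial stabilizer, and fix a finite basis of $G_p$. The constants below may depend on these choices.

Each orbit map $h\mapsto hx_i$ is a quasi-isometric embedding of $G_p$ in $X_{e_i}$. If $h$ is cyclically reduced in our basis, then $A_i(h)$ passes within bounded distance of $x_i$, so $d(x_i,hx_i)=|h|_i+O(1)$. Any $1\ne g\in G_p$ becomes a nontrivial cyclically reduced word $h$ after appending at most one letter. Hence $\ell_i=|h|_i+O(1)$ for all $i$. Proposition~\ref{flare}, applied to $h$, gives
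\[ 3\ell_0\le\max\{\ell_{-m},\ell_m\}+O(1). \]
Let $H(\rho)$ be the largest error term among the finitely many orbits. Theorem~\ref{bf} then applies with $\lambda=2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The dimension inequality holds by Lemma~\ref{mv} in case (a), and by Proposition~\ref{euler} in case (b). Apply Proposition~\ref{rank} and Theorem~\ref{comb}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Orient $T$ so that $\partial_0:V(E)\to M_0$ is the map $H_1(A;\U)\to H_1(F;\U)$ induced by inclusion. It is injective by Theorem~\ref{jai}(2). So $\dim W_Q=\dim\partial_0W_Q\le\dim\partial W_Q$ for every $Q$. Apply Proposition~\ref{rank} and Theorem~\ref{comb}.
\end{proof}

\section*{Epilogue}

Let $A$ be a vertex group of a cyclic splitting of $F$. Cyclic groups have no first homology with coefficients in $\U$, so the Mayer--Vietoris sequence shows that $H_1(A;\U)\to H_1(F;\U)$ is injective. The proof of the corollary therefore applies to $A$ directly, without Theorem~\ref{jai}. This answers the first question in \cite[Problem~1]{Mut}.

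The second question there asks whether such a group $F*_A$ can contain $BS(m,d)$ with $m,d>1$. It can. Take $F=\langle a\rangle*_{\langle a^2\rangle}\langle a^2,b\rangle$ and $A=\langle a^2,b\rangle$, with $\phi(a^2)=a^3$ and $\phi(b)=b$. Then $\langle a,t\rangle\cong BS(2,3)$ by Britton's lemma.

\begin{rmk}
The Main Theorem gives another proof of the theorem of \cite{OAI} on one-relator groups. Those with torsion are classically hyperbolic. A finitely generated torsion-free one-relator group is built from a free group by finitely many HNN extensions of one-relator groups over Magnus subgroups \cite{LinA}. Each stage has $\bt=0$ \cite{DL}, and Magnus subgroups of hyperbolic one-relator groups are quasiconvex \cite{LinB}. In the absence of Baumslag--Solitar subgroups, every stage is therefore hyperbolic by induction.
\end{rmk}

We have not answered the opening question for all graphs of free groups. Any counterexample must have unbounded path rank, positive second $L^2$-Betti number, and a nontrivial subgroup of positive Euler characteristic. Two further problems seem natural.

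\begin{prob}
Does case (a) of the Main Theorem hold for finitely generated free edge groups that are not assumed to be quasiconvex?
\end{prob}

\begin{prob}
Does a graph of free groups with bounded path rank have a canonical relatively hyperbolic structure extending that of \cite{LinC}?
\end{prob}

\end{document}
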